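\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
{\theorembodyfont{\normalfont}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The number of vertices of a geodesic net}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider graphs of geodesic segments whose unit tangent vectors add up to zero at every inner vertex. Such a net with $n$ leaves in $\bR^d$ has at most $C^n$ branch vertices, with $C$ independent of $d$, and exponentially many occur already in the plane. On Riemannian manifolds of bounded geometry their number is at most exponential in the length. Both bounds are obtained by reading a net as a nondeterministic particle system.
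\end{abstract}
\tableofcontents

\section{Introduction}

{\bf Motivation:}
Geodesic nets are the critical points of length among graphs. By a theorem of {\sc Allard} and {\sc Almgren} \cite{AA}, every stationary integral one-dimensional varifold is locally such a net. So its singular points are isolated, but the theorem does not bound their number.

{\sc Gromov} \cite{Gr} asked whether the boundary data of a planar net control the number of its vertices; see {\sc Nabutovsky} and {\sc Parsch} \cite{NP}, and {\sc Gournay} and {\sc Memarian} \cite{GM} for the question in $\bR^d$. Special planar classes were treated in \cite{Me,Pa}. The closest work known to us is a recent preprint of {\sc Frolov} \cite{Fr}, which we quote from memory and do not use. It gives the bound $(25n)^{2n^2}$ for planar nets with $n$ leaves and, answering a question of Becker-Kahn, a bound $\exp(O(L^4\log L))$ for closed nets of length $L$ on a closed surface. We know of no earlier bound of this kind in dimension $d\ge3$, and of no example with superpolynomially many vertices.

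Here we answer the question in all dimensions and find the order of growth. If $V_d(n)$ is the supremum of the number of branch vertices over all nets in $\bR^d$ with at most $n$ leaves, then
\begin{equation}\label{main}
2^{\lfloor (n-2)/6\rfloor}-1\ \le\ V_d(n)\ \le\ C^n\qquad(d\ge2,\ n\ge2)
\end{equation}
with an absolute constant $C$. The method comes from mechanics.

\begin{example}[nets as world lines]\quad\\
Call the first coordinate of $\bR^d$ time, and assume that it is constant on no edge. Write the forward unit tangent of an edge as $(m,p)\in\bR\times\bR^{d-1}$, and regard the edge as a particle of mass $m$ and momentum $p$.
\begin{enumerate}[$\bullet$]
\item
A vertex is balanced precisely if total mass and total momentum are conserved there. The incoming particles do not determine the outgoing ones. Apart from the exchange of mass, this is the collision rule of the nondeterministic systems of {\sc Knauf} and {\sc Quaschner} \cite{KQ}.
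\item
Under that rule three particles can collide infinitely often. Nets obey the additional constraint $m^2+\|p\|^2=1$, which plays the role of an energy law.
\hfill$\Diamond$
\end{enumerate}
\end{example}

The main idea we take from \cite[Section 3.3]{KQ} is this. Conservation of momentum makes a radial quantity monotone. A chain of collisions connecting all particles needs angular motion, and by the Cauchy--Schwarz inequality angular motion increases that quantity. For nets the corresponding quantity is the flux through spheres, which cannot exceed the number of leaves. So there is little angular motion, and the net can be cut into simpler pieces.

In the opposite direction, the three-particle trajectories of \cite{KQ} can be realised inside a net, because an edge passing through a collision point supplies the missing energy. This doubles the number of vertices at the price of six leaves.

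Uniform collision bounds for elastic systems are due to {\sc Burago}, {\sc Ferleger} and {\sc Kononenko} \cite{BFK}, see also \cite{FKM}. Exponentially many collisions of hard balls were constructed by {\sc Burago} and {\sc Ivanov} \cite{BI}, and in the plane by {\sc Qiu} \cite{Qi}. Our doubling shares with \cite{BI} the use of widely separated scales.
\bigskip\\
{\bf Contents:}
Section \ref{sec:notation} introduces nets, their clusters and radial coordinates.

In Section \ref{sec:upper} we estimate the radial flux (Lemma \ref{lem:flux}). In a spherical shell where it is nearly maximal, the net consists of almost radial strands (Lemma \ref{lem:strands}) and can be cut along cones (Proposition \ref{prop:shell}). Induction on the number of leaves then gives the upper bound in \eqref{main}. It also gives the bound $C^L$ for nets of length $L$ in Riemannian manifolds of any dimension (Theorem \ref{thm:upper}). Gromov's question is answered in the form of \cite{NP} in Corollary \ref{cor:gromov}.

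The lower bound in \eqref{main} is proved in Section \ref{sec:lower}, with embedded planar nets of multiplicity one (Theorem \ref{thm:lower}).

\section{Notation}\label{sec:notation}

\subsection{Nets}

Let $M$ be a complete Riemannian manifold of dimension $d\ge2$, with sectional curvatures in $[-1,1]$ and injectivity radius at least $1$. This includes $\bR^d$ and, after rescaling, every closed manifold. Balls $B(x,s)$ are open.

\begin{defi}\quad
\begin{enumerate}[$\bullet$]
\item
A {\bf net} $\Gamma$ is a finite graph without isolated vertices, together with a continuous map to $M$ that is a non-constant geodesic on each edge. Vertices of degree one are {\bf leaves}. All other vertices are {\bf inner} and must be {\bf balanced}: their outgoing unit tangent vectors have sum zero.
\item
An inner vertex is a {\bf branch vertex} if these vectors do not all lie on one line.
\item
$\Gamma$ is {\bf small} if for some $p\in M$ all inner vertices and all edges between them lie in $B(p,1/50)$, and every other edge joins an inner vertex to a leaf and has length $1/2$. These edges are the {\bf legs}. We fix $p$ and call the points of $B(p,1/10)$ {\bf centres}.
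\end{enumerate}
\end{defi}
The map need not be injective, and multiple edges are allowed. So integer multiplicities are included. Points and lengths are always counted on the graph. A prime denotes the derivative with respect to arc length $\sigma$ along an edge.

Let $U$ be a compact piece of $\Gamma$ without leaves, obtained by cutting edges at finitely many interior points, its {\em ends}. Let $f$ be smooth near the image of $U$. As the vertices are balanced,
\begin{equation}\label{stokes}
\int_U f''\dd\sigma=\sum_{\text{ends of }U}\partial_\nu f ,
\end{equation}
where $\nu$ is the outward unit tangent.

We also use the {\em maximum principle}: where the distance from a given point is less than $1$, it has no local maximum on $\Gamma$ except at leaves. Indeed, its square is strictly convex along edges, and at an inner vertex one of its outgoing derivatives is non-negative.

\subsection{Clusters}

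Let $\Gamma$ be a small net with $n$ legs. A {\em cluster} is a non-empty set $S$ of inner vertices. Let $n(S)$ be the number of edges with exactly one endpoint in $S$. Keep the edges within $S$, and replace each edge leaving $S$ by the geodesic of length $1/2$ with the same initial vector. This gives a small net with $n(S)$ legs, whose branch vertices are those of $\Gamma$ in $S$.

We call $j(S):=n-n(S)$ the {\em gain} of $S$. For a set $Z$ of inner vertices let
\[
\cost(Z):=\inf\Big\{\sum_{S\in\mathcal S}2^{-j(S)}\ \Big|\ \mathcal S\text{ covers }Z\text{ by clusters with }j(S)\ge1\Big\}.
\]
This is subadditive in $Z$. Our aim is to bound the cost of the set of branch vertices by an absolute constant. Two simple facts will be used to choose the clusters.

\begin{lemma}[selection]\label{lem:select}\quad
\begin{enumerate}[1.]
\item
Let $k:(0,T)\to\mathbb Z$ satisfy $\int_0^T2t\,k(t)\dd t\ge A^2/2$ with $A>0$. Then the set of $t$ with $k(t)\ge1$ and $t\ge A/(2k(t))$ has positive measure.
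\item
Let radii $t(x)>0$ be assigned to the points of a finite subset $Z$ of a metric space. Then $Z$ is covered by a subfamily of the balls $B(x,t(x))$ in which distinct members satisfy $\dist(x,x')\ge\max(t(x),t(x'))$. In particular the balls with half these radii are disjoint.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
\begin{enumerate}[1.]
\item
Otherwise, for each $j\ge1$ the set $\{k\ge j\}$ lies in $(0,A/(2j))$ up to a null set. The integral is then at most $\sum_{j\ge1}A^2/(4j^2)<A^2/2$.
\item
Repeatedly choose a point of largest radius among those not yet covered.
\hfill$\Box$
\end{enumerate}

\subsection{Radial coordinates}

Fix a small net with $n$ legs and a centre $z$, and put $r:=\dist(z,\cdot)$. Then $r<1$ on the whole net, $r<1/8$ on the inner vertices and the edges between them, and $r>1/4$ at the leaves.

For $r>0$ let $\omega:=\exp_z^{-1}(\cdot)/r$ be the {\em direction}, a point of the unit sphere in $T_zM$. On that sphere we use the angular distance, and we call its balls {\em caps}. The Hessian and Rauch comparison theorems give
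\begin{equation}\label{compare}
r''\ge(1-r'^2)\cot r\ge0\qquad\text{and}\qquad
\|\omega'\|\le\frac{\sqrt{1-r'^2}}{\sin r}
\end{equation}
along edges. They also show that two points with $r=s\le1/4$ whose directions make an angle $\theta$ have distance at most $\theta\sinh s\le2s\theta$. For $s\le1/4$ we will use $\tan s\le2s$ and $s^2\le2\sin^2s$.

A radius $s\in(0,1/4]$ is {\em regular} if the level set $\{r=s\}\subseteq\Gamma$ contains no vertex and no point with $r'=0$. All but finitely many radii are regular. For these we define the {\em particle number} and the {\em flux}
\[
N_z(s):=\#\{r=s\},\qquad \Theta_z(s):=\sum_{\{r=s\}}|r'|\ \le\ N_z(s).
\]
By a change of variables on each edge, for $h\ge0$ supported in $[0,1/4]$,
\begin{equation}\label{coarea}
\int_\Gamma h(r)\,|r'|\dd\sigma=\int h\,N_z\dd s,\qquad
\int_\Gamma h(r)\,r'^2\dd\sigma=\int h\,\Theta_z\dd s .
\end{equation}
Since $r$ is convex on each leg, the radius $1/4$ is regular and $N_z(1/4)=n$. A regular radius is {\em good} if $N_z(s)=n$ and $\Theta_z(s)>n-1$. Finally, the {\em defect} $D(z)\ge0$ is defined by
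\[
D(z)^2:=\int_0^{1/4}2t\,\big(n-N_z(t)\big)_+\dd t .
\]
We omit $z$ when only one centre is involved.

\section{Upper bounds}\label{sec:upper}

Until Theorem \ref{thm:upper}, $\Gamma$ is a small net with $n$ legs, and $m:=\lceil n/2\rceil$.

\subsection{Radial flux}

Part 1 of the next lemma is the classical monotonicity formula, compare \cite{AA}. It takes the place of the monotonicity of radial momentum in \cite{KQ}. Part 2 uses that all edges have unit tension.

\begin{lemma}[radial flux]\label{lem:flux}\quad\\
For every centre $z$ and every regular radius $s$ the following hold.
\begin{enumerate}[1.]
\item
$\Theta$ is non-decreasing and $\Theta\le n$. The sum of the degrees of the vertices located at $z$ is at most $\Theta(s)$.
\item
$\displaystyle n-\Theta(s)\le\frac2{s^2}\int_0^s2t\,(n-N(t))_+\dd t\le\frac{2D^2}{s^2}$.
\item
The length of $\{r<s\}$ lies between $\int_0^s\Theta\dd t$ and $2ns$.
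\item
$\int_{\{s<r<1/4\}}(1-r'^2)\dd\sigma\le8D^2/s$. In particular, if $D=0$, then all branch vertices are located at $z$.
\item
If $0<a<b\le1/4$ and $2D^2/a^2<(b-a)/b$, then $(a,b)$ contains a good radius.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
\begin{enumerate}[1.]
\item
For regular $a<b$, \eqref{stokes} and \eqref{compare} give
\begin{equation}\label{mono}
\Theta(b)-\Theta(a)=\int_{\{a<r<b\}}r''\dd\sigma\ge0 .
\end{equation}
Moreover $\Theta(1/4)\le N(1/4)=n$. For small $s$, each edge germ issuing from $z$ is radial and contributes $1$ to $\Theta(s)$.
\item
Let $f:=\int_0^r\sin^2t\dd t$. By \eqref{compare},
\[
f''=r'^2\sin2r+r''\sin^2r\ge(1+r'^2)\sin r\cos r\ge|r'|\sin2r .
\]
Apply \eqref{stokes} to $\{\eps\le r\le s\}$ and let $\eps\to0$. With \eqref{coarea} we get $\Theta(s)\sin^2s\ge\int_0^sN(t)\sin2t\dd t$. Hence
$(n-\Theta(s))\sin^2s\le\int_0^s(n-N(t))\sin2t\dd t$, which implies the claim.
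\item
The lower bound follows from \eqref{coarea}. The function $f:=1-\cos r$ satisfies $f''\ge\cos r$. So by \eqref{stokes} the length is at most $\Theta(s)\tan s\le2ns$.
\item
We have $1-r'^2\le2r\,r''$. Write $r=s+\int_s^r\mathrm{d}t$ and use \eqref{mono} and Part 2. The integral is then at most
\[
2s\,(n-\Theta(s))+2\int_s^{1/4}(n-\Theta(t))\dd t\le8D^2/s .
\]
If $D=0$, all edges are radial in $\{0<r<1/4\}$, so this set contains no branch vertex.
\item
At the regular radii in $(a,b)$, Part 2 gives $\Theta>n-1$ and thus $N\ge n$. Suppose that $N\ge n+1$ at all of them. By \eqref{compare}, $r''\ge(|r'|-r'^2)/r$. Then \eqref{mono} and \eqref{coarea} give
\[
\frac{2D^2}{a^2}\ge\int_{\{a<r<b\}}r''\dd\sigma\ge\int_a^b\frac{N-\Theta}{t}\dd t\ge\frac{b-a}b ,
\]
a contradiction.
\hfill$\Box$
\end{enumerate}

The defect is small at a point that $m$ paths pass closely. This corresponds to a near total collision.

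\begin{lemma}[near total collision]\label{lem:waist}\quad\\
Let $x$ be a centre and $0<\ell\le1/4$. Suppose that $\Gamma$ contains $m$ paths, no two sharing a segment of an edge. Suppose that the $i$--th path has a point at distance at most $d_i$ from $x$, and that both its endpoints have distance at least $\ell$ from $x$. If $4\sum_id_i^2<\ell^2$, then $D(x)^2\le2\sum_id_i^2$.
\end{lemma}
\textbf{Proof:}
For regular $t<\ell$, every path with $d_i<t$ crosses the sphere of radius $t$ about $x$ twice. So $(n-N_x(t))_+\le2\,\#\{i\mid d_i\ge t\}$, and
\[
\int_0^\ell2t\,(n-N_x(t))_+\dd t\le2\sum_id_i^2 .
\]
By Lemma \ref{lem:flux}.2, $\Theta_x>n-1$ at regular radii slightly below $\ell$. By monotonicity, $N_x\ge n$ at all larger regular radii. So these do not contribute to $D(x)$.
\hfill$\Box$\\[2mm]
On the scale of the smallest defect, balls provide the clusters we need.

\begin{lemma}[covering by balls]\label{lem:core}\quad\\
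Assume that the minimum $D_0$ of $D$ over the branch vertices is positive. Let $z$ be a branch vertex and $a\ge D_0$. Then the set of branch vertices in $B(z,a)$ has cost at most $10^5a/D_0$.
\end{lemma}
\textbf{Proof:}
These vertices lie in $B(z,a')$ with $a':=\min(a,1/8)$. For each of them, say $x$, Lemma \ref{lem:select}.1 provides a regular radius $t=t(x)$ with
\[
j:=n-N_x(t)\ge1\qquad\text{and}\qquad t\ge D(x)/(2j).
\]
Every edge that leaves the cluster of inner vertices in $B(x,t)$ crosses the boundary sphere. So this cluster has gain at least $j$.

Fix $j$ and apply Lemma \ref{lem:select}.2 to the vertices with this value of $j$. Suppose that more than one ball is selected. Then all selected radii are at most $2a'$. So the disjoint balls $B(x,t/2)$ lie in $B(z,2a')$, which contains length at most $4na'$.

On $(t/4,t/2)$, Lemma \ref{lem:flux}.1 and \ref{lem:flux}.2 give
\[
\Theta_x\ge\max(2,\,n-128j^2)\ge\frac n{65j^2}.
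\]
By Lemma \ref{lem:flux}.3, $B(x,t/2)$ therefore contains length at least $nD_0/(520j^3)$. So in any case at most $2080\,j^3a/D_0$ balls are selected. The claim follows from $\sum_{j\ge1}j^32^{-j}=26$.
\hfill$\Box$

\subsection{Shells}

Let $z$ be a centre with $D=D(z)>0$, and let $a<b$ be good radii. The {\em shell} $\{a\le r\le b\}\subseteq\Gamma$ is a graph with $n$ ends on its inner sphere and $n$ ends on its outer sphere. Put
\begin{equation}\label{alpha}
\alpha:=\frac{4D}a\Big(1-\frac ab+\frac{8D^2}{a^2}\Big)^{1/2}>0 .
\end{equation}

\begin{lemma}[strands]\label{lem:strands}\quad
\begin{enumerate}[1.]
\item
The shell contains $n$ edge-disjoint paths $\gamma_1,\ldots,\gamma_n$ from the inner to the outer sphere. We call them {\bf strands}. Every end belongs to one of them.
\item
Let $\gamma_0$ be the union of the remaining edges of the shell. The angular lengths $\alpha_i:=\int_{\gamma_i}\|\omega'\|\dd\sigma$ satisfy $\sum_{i=0}^n\alpha_i^2\le\alpha^2$.
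\end{enumerate}
\end{lemma}
\textbf{Proof:}
\begin{enumerate}[1.]
\item
By Menger's theorem, the maximal number of such edge-disjoint paths equals the minimal number $k$ of edges separating the two sets of ends. Cut $k$ separating edges at their midpoints. Let $U$ be the union of the components that meet the inner sphere.

We apply \eqref{stokes} to $r$ on $U$. The ends on the inner sphere contribute $-\Theta(a)$. Each cut edge contributes at most $1$, since two halves in $U$ cancel. As $r''\ge0$, we get $k\ge\Theta(a)>n-1$. The ends have degree one, so $n$ paths use all of them.
\item
Let $E_i:=\int_{\gamma_i}(1-r'^2)\dd\sigma$. By Lemma \ref{lem:flux}.4, $\sum_{i=0}^nE_i\le E:=8D^2/a$. Writing $1=r'^2+(1-r'^2)$ and using \eqref{coarea}, we obtain
\[
\sum_{i=0}^n\int_{\gamma_i}\frac{\mathrm{d}\sigma}{r^2}\le n\Big(\frac1a-\frac1b\Big)+\frac E{a^2}.
\]
Each of the $n$ strands contributes at least $1/a-1/b$ to this sum. Hence every term, including the one with $i=0$, is at most $1/a-1/b+E/a^2$. By \eqref{compare} and the Cauchy--Schwarz inequality,
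\[
\alpha_i^2\le2E_i\int_{\gamma_i}\frac{\mathrm{d}\sigma}{r^2}\le2E_i\Big(\frac1a-\frac1b+\frac E{a^2}\Big).
\]
Summation gives \eqref{alpha} as the bound.
\hfill$\Box$
\end{enumerate}

We fix a choice of strands. For a unit vector $e\in T_zM$ let $g$ be the angle between $\omega$ and $e$, a function on the shell. Put $\theta_i:=\min_{\gamma_i}g$, and number the strands so that $\theta_1\le\ldots\le\theta_n$. We define
\[
W(e):=\Big(\sum_{i=1}^m\theta_i^2\Big)^{1/2},
\]
and call $e$ {\em narrow} if $W(e)<5\alpha$.

\begin{proposition}[cutting a shell]\label{prop:shell}\quad
\begin{enumerate}[1.]
\item
The set of vertices in the shell whose direction is not narrow has cost at most $624$.
\item
Let $e$ be narrow and $a<s<b$, and suppose that $x:=\exp_z(se)$ is a centre. If $24s\alpha<\min(s-a,b-s)$, then $D(x)\le17s\alpha$.
\end{enumerate}
\end{proposition}
\textbf{Proof:}
\begin{enumerate}[1.]
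\item
Let $e$ be the direction of such a vertex, so that $W:=W(e)\ge5\alpha$. We first find a suitable cap about $e$, and then count caps.
\begin{enumerate}[$\bullet$]
\item
For $0<\rho<\theta_m$ let $S_\rho$ be the cluster of vertices in the shell with $g<\rho$. Let $k(\rho):=\#\{i\mid\theta_i<\rho\}\le m-1$, and let $X(\rho)$ be the number of points of the shell with $g=\rho$. We omit the finitely many values that $g$ takes at vertices and ends.

An edge leaving $S_\rho$ contains a point of the shell with $g=\rho$, or an end with $g<\rho$. There are at most $2k(\rho)$ such ends. Since $n\ge2m-1$,
\[
j(S_\rho)\ge n-2k(\rho)-X(\rho)\ge m-k(\rho)-X(\rho).
\]
By the definition of $W$,
\[
\int_0^{\theta_m}2\rho\,(m-k(\rho))\dd\rho=W^2 .
\]
Only $\gamma_0,\ldots,\gamma_{m-1}$ meet $\{g<\theta_m\}$. We have $|g'|\le\|\omega'\|$, and $g\le\theta_i+\alpha_i$ on $\gamma_i$ for $i\ge1$. Therefore
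\begin{align*}
\int_0^{\theta_m}2\rho\,X(\rho)\dd\rho
&=\int_{\{g<\theta_m\}}2g\,|g'|\dd\sigma
\le2\theta_m\alpha_0+\sum_{i=1}^{m-1}2(\theta_i+\alpha_i)\alpha_i\\
&\le2W\alpha+2\alpha^2\le W^2/2 .
\end{align*}
By Lemma \ref{lem:select}.1 there are a radius $\rho$ and an integer $j\ge1$ with
\begin{equation}\label{cap}
j(S_\rho)\ge j\qquad\text{and}\qquad\rho\ge W/(2j).
\end{equation}
\item
Fix $j$ and apply Lemma \ref{lem:select}.2 on the sphere to the directions with this value of $j$. The selected caps, taken with radii $\rho/2$, are disjoint.

Suppose that $n\ge96j^2$. By \eqref{cap},
\[
\sum_{i=1}^m(\theta_i+\alpha_i)^2\le(W+\alpha)^2\le6j^2\rho^2 .
\]
So at most $24j^2$ of the first $m$ strands have $\theta_i+\alpha_i\ge\rho/2$. Hence each halved cap contains the entire $\omega$--image of at least $n/4$ strands. Thus at most four caps are selected.

Suppose that $n<96j^2$. By the maximum principle, every vertex of the shell is joined within the shell to the outer sphere. So each halved cap contains the direction of an end on the outer sphere, or else contains angular length at least $\rho/2\ge5\alpha/(4j)$. The total angular length is at most $\sqrt{n+1}\,\alpha\le10j\alpha$. Thus at most $n+8j^2\le104j^2$ caps are selected.
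\end{enumerate}
The cost is therefore at most $104\sum_{j\ge1}j^22^{-j}=624$.
\item
For $1\le i\le m$ the strand $\gamma_i$ has a point with $r=s$. Its distance from $x$ is at most $d_i:=2s(\theta_i+\alpha_i)$, and $\sum_id_i^2\le(12s\alpha)^2$. The endpoints of the strands have distance at least $\ell:=\min(s-a,b-s)$ from $x$. Lemma \ref{lem:waist} gives $D(x)\le12\sqrt2\,s\alpha$.
\hfill$\Box$
\end{enumerate}

\begin{remark}[comparison with chain-closing]\quad\\
In \cite{KQ} time is divided at the moments when the collisions have connected all particles. Before such a moment the system falls into independent subsystems. Our shells correspond to these time intervals, but we allow them to be connected. We cut a few edges, provided that more ends are lost than edges are cut. The cut is found by averaging over the level sets of a squared function, as in the proof of {\sc Cheeger}'s inequality \cite{Ch}. This is what makes the cost independent of $n$.
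\hfill$\Diamond$
\end{remark}

\subsection{Exponential upper bounds}

The ratio between the size of a net and its smallest defect can be arbitrarily large. The next proof shows that boundedly many shells suffice nevertheless, if two centres are used.

\begin{proposition}[bounded cost]\label{prop:cost}\quad\\
There is an absolute constant $C_0\ge1$ with the following property. If the branch vertices of a small net are not all located at one point, then their set has cost at most $C_0$.
\end{proposition}
\textbf{Proof:}
By Lemma \ref{lem:flux}.4, $D>0$ at every centre. Let $x_0$ be a branch vertex with minimal defect $D_0:=D(x_0)$. All inner vertices lie in $B(x_0,1/25)$.

We fix absolute constants $\eta$ and then $K$, such that $1/\eta$ is an even positive integer and
\begin{equation}\label{constants}
24\cdot32\cdot340\,\sqrt{11\eta}<1,\qquad
128\,(340/K)^2<\eta,\qquad \eta K\ge1 .
\end{equation}
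Put $s_k:=2^kKD_0$ for $k\ge0$.
\begin{enumerate}[$\bullet$]
\item
{\bf The exterior.}
If $s_k<1/25$, Lemma \ref{lem:flux}.5 provides a good radius $a_k\in(s_k/2,s_k)$ for the centre $x_0$. Then $1/4$ is good as well. By \eqref{alpha}, the shell with radii $a_k$ and $1/4$ has
\begin{equation}\label{alphak}
\alpha\le10D_0/s_k .
\end{equation}
Let $k$ be the first index for which $s_k\ge1/25$, or for which this shell has no narrow direction. Put $s:=s_k$. By Proposition \ref{prop:shell}.1, the branch vertices outside $B(x_0,s)$ have cost at most $624$.

If $k=0$, the others have cost at most $10^5K$ by Lemma \ref{lem:core}, and we are done. So let $k\ge1$, and hence $s<2/25$.
\item
{\bf A second centre.}
The shell with index $k-1$ has a narrow direction $e$. The point $x_1:=\exp_{x_0}(se)$ is a centre, and $\dist(x_0,x_1)=s$. For that shell, \eqref{alphak} gives $s\alpha\le20D_0$, whereas
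\[
\min(s-a_{k-1},\,1/4-s)\ge s/2\ge KD_0>480D_0 .
\]
So $D(x_1)\le340D_0$ by Proposition \ref{prop:shell}.2.
\item
{\bf The interior.}
Every point of $B(x_0,s)$ has distance in $[s/2,2s]$ from $x_0$ or from $x_1$. Let $z$ be either of these centres. Divide $[s/2,2s]$ into $3/(2\eta)$ closed intervals $I$ of length $h:=\eta s$. For each $I$ choose good radii
\[
a\in(\min I-2h,\ \min I-h),\qquad b\in(\max I+h,\ \max I+2h).
\]
These intervals lie in $[s/4,3s]\subseteq(0,1/4)$. They contain good radii by Lemma \ref{lem:flux}.5, since $32D(z)^2/s^2<\eta/4$.

The resulting shell has $1-a/b\le10\eta$ and $8D(z)^2/a^2<\eta$. So for $t\in I$, \eqref{alpha} and \eqref{constants} give
\[
24\,t\alpha\le24\cdot32\cdot340\,\sqrt{11\eta}\,D_0<D_0\le h<\min(t-a,b-t).
\]
Let $x$ be a branch vertex with $t:=\dist(z,x)\in I$. If its direction were narrow, Proposition \ref{prop:shell}.2 would give $D(x)\le17t\alpha<D_0$, contrary to the choice of $x_0$. So Proposition \ref{prop:shell}.1 applies to all these vertices.
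\end{enumerate}
We have used $3/\eta$ shells in the last step. Thus $C_0:=10^5K+624\,(1+3/\eta)$ has the required property.
\hfill$\Box$

\begin{theorem}[exponential upper bounds]\label{thm:upper}\quad\\
There is an absolute constant $C$, independent of $M$ and $d$, such that:
\begin{enumerate}[1.]
\item
A small net with $n$ legs has at most $C^n$ branch vertices.
\item
A net in $\bR^d$ with $n$ leaves has at most $C^n$ branch vertices.
\item
Let $\Gamma$ be a net in $M$ and $A\subseteq M$. Suppose that the $1/10$--neighbourhood of $A$ contains no leaf, and that $\Gamma$ has length $L$ in it. Then $A$ contains at most $C^L$ branch vertices. In particular, a net without leaves of total length $L$ has at most $C^L$ branch vertices.
\end{enumerate}
\end{theorem}
\textbf{Proof:}
\begin{enumerate}[1.]
\item
We prove the bound $C_1^n$, with $C_1:=2C_0$, by induction on $n$. If all branch vertices are located at one point, there are at most $n/2$ of them by Lemma \ref{lem:flux}.1. The same lemma shows that there are none for $n\le1$.

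Otherwise Proposition \ref{prop:cost} gives a cover $\mathcal S$ by clusters with $j(S)\ge1$ and $\sum_S2^{-j(S)}\le C_0$. Each cluster defines a small net with $n-j(S)<n$ legs. So the number of branch vertices is at most
\[
\sum_{S\in\mathcal S}C_1^{\,n-j(S)}\le\frac{C_1^n}{C_0}\sum_{S\in\mathcal S}2^{-j(S)}\le C_1^n .
\]
\item
Delete the edges joining two leaves, shrink the net by a homothety, and extend the legs. Then Part 1 applies.
\item
Let $x\in A$ be a branch vertex. As the distance from $x$ is $1$--Lipschitz along $\Gamma$, there is a radius $t\in(1/100,1/50)$ whose sphere contains no vertex and at most $100L$ points of $\Gamma$. Cut $\Gamma$ at that sphere, keep the components inside that contain a vertex, and extend the cut edges to length $1/2$. This gives a small net with at most $100L$ legs. So $B(x,1/100)$ contains at most $C_1^{100L}$ branch vertices.

Now choose a maximal $1/100$--separated set of branch vertices in $A$. The balls of radius $1/200$ about its points are disjoint. By the maximum principle, each contains length at least $1/200$. So the set has at most $200L$ points, and $A$ contains at most $200L\,C_1^{100L}$ branch vertices. We can take $C:=e^{200}C_1^{100}$ in all three parts.
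\hfill$\Box$
\end{enumerate}

In the formulation of \cite{NP}, the boundary vertices may have any degree. The {\em imbalance} of a vertex is the norm of the sum of its outgoing unit tangent vectors.

\begin{corollary}[Gromov's question]\label{cor:gromov}\quad\\
Let a finite graph of straight segments in $\bR^d$, $d\ge2$, have $k$ unbalanced vertices, with total imbalance $I$. Then it has at most $C^{I+2k}$ balanced branch vertices.
\end{corollary}
\textbf{Proof:}
For an integer $q\ge2$, the sums of $q$ unit vectors fill the closed ball of radius $q$. So a vertex of imbalance $w$ can be balanced by attaching $\lfloor w\rfloor+2$ new edges ending in leaves. The result is a net with at most $I+2k$ leaves.
\hfill$\Box$

\section{Nets with exponentially many vertices}\label{sec:lower}

We now work in $\bR^2$ with coordinates $(t,y)$, and call $\{y=0\}$ the {\em axis}.

\subsection{A messenger between two particles}

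Consider three particles of equal mass on a line, the middle one colliding alternately with the outer two, as in \cite[Sections 3.2 and 3.3]{KQ}. Since kinetic energy need not be conserved, the collision times can be prescribed arbitrarily.

\begin{lemma}[prescribed collision times]\label{lem:messenger}\quad\\
Let $\ell\ge1$ and $t_{-1}<t_0<\ldots<t_{\ell+2}$. There are numbers $y_{-1},\ldots,y_{\ell+2}$ with $(-1)^iy_i>0$ and
\begin{equation}\label{momentum}
\sum_{j:\ 0<|j-i|\le2}\frac{y_j-y_i}{|t_j-t_i|}=0\qquad(1\le i\le\ell).
\end{equation}
\end{lemma}
\textbf{Proof:}
Start with $y_{-1}=y_1=-1$ and $y_0=y_2=1$, and solve \eqref{momentum} successively for $y_{i+2}$. Inductively, $(-1)^i(y_i-y_{i-2})\ge0$ and $(-1)^i(y_i-y_{i\pm1})>0$. So \eqref{momentum} gives $(-1)^i(y_{i+2}-y_i)>0$.
\hfill$\Box$\\[2mm]
The upper particle visits the points $(t_i,y_i)$ with even $i$, the lower one those with odd $i$, and the messenger visits them in turn. Equation \eqref{momentum} is conservation of momentum at the $i$--th collision.

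\subsection{Doubling the number of vertices}

A planar graph of segments is a net precisely if its length is critical with respect to the positions of the inner vertices. The Hessian of the length, evaluated on vertex displacements $\xi$ and $\zeta$, is
\begin{equation}\label{hessian}
H(\xi,\zeta)=\sum_{\text{edges }pq}\frac{\langle\xi_p-\xi_q,\nu_{pq}\rangle\,\langle\zeta_p-\zeta_q,\nu_{pq}\rangle}{\|p-q\|},
\end{equation}
with $\nu_{pq}$ a unit normal of the edge. We call the net {\em nondegenerate} if $H$ is positive definite on the displacements that vanish at the leaves. As in \cite[Section 4.2]{KQ}, the implicit function theorem then lets the net follow small motions of its leaves smoothly.

We call a family of edges {\em tidy} if any two of them are disjoint, or are not parallel, or point in opposite directions from a common vertex. This property is preserved by affine maps, by subdivision, and by small motions of the vertices. It implies that no two edges share a segment.

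\begin{theorem}[exponential lower bound]\label{thm:lower}\quad\\
For every $k\ge1$ there is a connected net in $\bR^2$ with at most $6k+2$ leaves and at least $2^k-1$ branch vertices. It is embedded, so that all edges have multiplicity one.
\end{theorem}
\textbf{Proof:}
We construct connected, nondegenerate, tidy nets $\Gamma_k$, $k\ge0$, with at most $6k+2$ leaves. They will have no vertex on the axis, and will meet the axis in at least $2^{k+1}-1$ distinct points. Let $\Gamma_0$ be a vertical segment crossing the axis. Suppose that $\Gamma_k$ is given, and put $\ell:=2^{k+1}-1$.
\begin{enumerate}[$\bullet$]
\item
{\bf Three new strands on the axis.}
Choose $t_1<\ldots<t_\ell$ and edges $e_i$ of $\Gamma_k$ through $P_i:=(t_i,0)$. These edges are distinct and not horizontal. Subdivide $e_i$ at $P_i$. Choose further times $t_{-1}<t_0<t_1$ and $t_\ell<t_{\ell+1}<t_{\ell+2}$, and define $P_i:=(t_i,0)$ for them, too.

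Add all edges $P_iP_j$ with $0<|i-j|\le2$ and at least one index in $\{1,\ldots,\ell\}$. At most six of them have an endpoint with index outside this range. Each of those gets its own leaf there.

Every $P_i$ with $1\le i\le\ell$ has two new edges to the left and two to the right. So we obtain a net $\Gamma(0)$.
\item
{\bf $\Gamma(0)$ is nondegenerate.}
Let $\xi$ vanish at the leaves and satisfy $H(\xi,\xi)=0$. Then every term of \eqref{hessian} vanishes. The terms of the old edges, subdivided or not, show that the restriction of $\xi$ to $\Gamma_k$ is a null vector of the Hessian of $\Gamma_k$. So $\xi$ vanishes at the old vertices, and $\xi_{P_i}$ is parallel to $e_i$.

The terms of the new edges show that the vertical components of the $\xi_{P_i}$ all equal their value at a leaf, which is zero. Since $e_i$ is not horizontal, $\xi=0$.
\item
{\bf Lifting the strands off the axis.}
Take the $y_i$ from Lemma \ref{lem:messenger}, and move the new leaves from $(t_j,0)$ to $(t_j,\eps y_j)$. For small $\eps$ we obtain a smooth family of nondegenerate nets $\Gamma(\eps)$.

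Its derivative $\xi$ at $\eps=0$ is determined by its values at the leaves and by the condition that $H(\xi,\zeta)=0$ for all $\zeta$ vanishing at the leaves. We can write it down. Put $\xi=0$ at the old vertices, and for $1\le i\le\ell$ let $\xi_{P_i}$ be the vector parallel to $e_i$ with vertical component $y_i$. Then the old edges contribute nothing to $H(\xi,\zeta)$, and the contribution of the new ones vanishes by \eqref{momentum}. Hence
\begin{equation}\label{lift}
P_i(\eps)=\big(t_i+O(\eps),\ \eps y_i+O(\eps^2)\big).
\end{equation}
\item
{\bf Crossings.}
Let $\eps>0$ be small. By \eqref{lift}, no vertex lies on the axis. For $0\le i\le\ell$, the messenger edge $P_iP_{i+1}$ crosses the axis at a point that converges to an interior point of $(t_i,t_{i+1})$ as $\eps\to0$. For $1\le i\le\ell$, one half of $e_i$ crosses it at a point that converges to $t_i$. These are $2\ell+1=2^{k+2}-1$ distinct points.
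\item
{\bf $\Gamma(\eps)$ is tidy.}
For two old edges this follows by continuity. The same is true for an old and a new edge, since an old edge of $\Gamma(0)$ is either not horizontal or disjoint from the axis.

For two new edges, divide the vertical coordinate by $\eps$. By \eqref{lift} they converge to segments between the points $(t_i,y_i)$. Among these segments, those of the upper particle lie above the axis, and those of the lower particle lie below it. Segments of the same particle have disjoint open time intervals. A messenger segment meets a segment of an outer particle at most in a common endpoint. If that endpoint is the position of two leaves, the two segments are not parallel. So the limit is tidy, and hence so is $\Gamma(\eps)$ for small $\eps>0$.
\end{enumerate}
We set $\Gamma_{k+1}:=\Gamma(\eps)$ for such an $\eps$, which completes the induction.

For $k\ge1$, the last step gave $\Gamma_k$ a set of $2^k-1$ vertices of degree six at distinct points. Any two edges of $\Gamma_k$ have at most one point in common. Shorten the legs slightly, so that no leaf lies on another edge, and declare every point with several preimages to be a single vertex. Such a vertex is balanced, being a union of balanced stars. The resulting net is embedded, and each of the $2^k-1$ points above is a branch vertex.
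\hfill$\Box$\\[2mm]
Theorems \ref{thm:upper}.2 and \ref{thm:lower} together prove \eqref{main}.

\begin{remarks}[scope of the results]\quad
\begin{enumerate}[1.]
\item
Shrink the nets of Theorem \ref{thm:lower} into the unit ball $A$ and extend their legs. Their length in the $1/10$--neighbourhood of $A$ is then $O(k)$. So Theorem \ref{thm:upper}.3 is also sharp up to the value of $C$. We do not know whether nets without leaves in a fixed closed manifold can attain exponential growth.
\item
Since stationary integral $1$--varifolds are locally nets \cite{AA}, Theorem \ref{thm:upper}.3 bounds the number of their singular points in terms of their mass.
\item
We have determined $\log V_d(n)$ up to a constant factor only. Our value of $C$ is very large, and the optimal base remains open.
\hfill$\Diamond$
\end{enumerate}
\end{remarks}

\end{document}
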